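\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Volume does not bound the shortest closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\Ll}{{\mathcal{L}}}
\newcommand{\Ss}{{\mathcal{S}}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\HM}{{\rm HM}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\p}{{\partial}}

\begin{document}
\maketitle

\begin{abstract}
We construct Riemannian metrics on a closed four-manifold whose volume
tends to zero while the shortest closed geodesic keeps length one.
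This gives a negative answer, in every dimension $n\ge4$, to Gromov's
question whether volume bounds the length of the shortest closed
geodesic. For $n\ge10$ the examples can be chosen simply connected.
Consequently, volume gives no upper bound for the action level at which
heat flow homology first differs from the homology of the manifold.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a closed connected Riemannian manifold $(M,g)$ of dimension $n$ and
write $\Ll M$ for the space of smooth loops $\gamma:S^1=\R/\Z\to M$.
A smooth potential $V:S^1\times M\to\R$ determines the {\bf action}
$$
  \Ss_V(\gamma)=\int_0^1\Bigl(\tfrac12|\dot\gamma|^2
  -V_t(\gamma)\Bigr)\,dt ,
$$
whose downward $L^2$ gradient equation is the {\bf heat equation}
\begin{equation}\label{eq:heat}
  \p_s\gamma=\nabla_t\p_t\gamma+\nabla V_t(\gamma).
\end{equation}
For $\Ss_V$ Morse and $a$ a regular value, Weber~\cite{We-heat} counts
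solutions of a generic perturbation of~(\ref{eq:heat}) to obtain a
chain complex on the critical points below level $a$. Its homology
$\HM^a_*(\Ll M,\Ss_V)$ is called {\bf heat flow homology}. It computes
both the filtered Floer homology of $T^*M$~\cite{SaWe} and the singular
homology of the sublevel set~\cite{We-fol}.

For $V=0$ the critical points are the constant loops and the closed
geodesics. In this text a closed geodesic is always nonconstant, and
$$
  \ell(M,g):=\text{length of a shortest closed geodesic of $(M,g)$}.
$$
This number is finite by the theorem of Lyusternik and Fet. Below
action $\ell^2/2$ the heat flow shrinks every loop to a point and heat
flow homology is just the homology of $M$. The first quantitative
question about the action filtration is therefore how large $\ell$ can
be. In 1983 Gromov~\cite[p.~135]{Gr} asked whether there is a constant
$c_n$ such that
\begin{equation}\label{eq:gromov}
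  \ell(M,g)\le c_n\,\Vol(M,g)^{1/n}
\end{equation}
for every closed Riemannian $n$-manifold. We show that there is none
for $n\ge4$, even if the constant may depend on the manifold.

\begin{theorem}\label{thm:main}
For every $n\ge4$ there are a closed connected orientable $n$-manifold
$M$ and a constant $D$ with the following property. For every
$\delta>0$ there is a smooth Riemannian metric $g$ on $M$ such that
$$
  \ell(M,g)\ge1,\qquad \Vol(M,g)\le\delta,\qquad \diam(M,g)\le D.
$$
If $n\ge10$, then $M$ can be chosen simply connected or, more generally,
with any prescribed finitely presented fundamental group.
\end{theorem}

Gromov~\cite{Gr} proved~(\ref{eq:gromov}) for essential manifolds, for
instance aspherical ones. Croke~\cite{Cr} proved it for the two-sphere,
which completes dimension two. Treibergs~\cite{Tr} and Croke~\cite{Cr}
proved it for convex hypersurfaces of Euclidean space. On arbitrary
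closed manifolds the inequality holds if closed geodesics are replaced
by geodesic loops (Sabourau~\cite{Sab}) or by stationary one-cycles
(Nabutovsky and Rotman~\cite{NaRo}). In the opposite direction,
Babenko~\cite{Ba} showed that orientable inessential manifolds carry
metrics of small volume without short noncontractible loops. Alshawa and
Cheng~\cite{AlCh} constructed three-spheres of small volume which are
hard to sweep out by short loops. Neither result rules out short
contractible closed geodesics. For general Reeb flows the analogue
of~(\ref{eq:gromov}) fails by work of Abbondandolo, Bramham, Hryniewicz,
Salom\~ao~\cite{ABHS} and Sa\u{g}lam~\cite{Sag}, but these constructions
do not produce Riemannian metrics. The recent results~\cite{OAI,CDZ}
concern the number of closed geodesics. To our knowledge
inequality~(\ref{eq:gromov}) had been neither proved nor disproved in
any dimension $n\ge3$. The survey~\cite{CrKa} describes the background.

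\subsection{Profiles}\label{subsec:profiles}

Shrinking the fibers of a torus bundle makes the volume small. Usually
it also creates a short closed geodesic, at a place where the length of
some loop in the fiber is extremal. To avoid such places we let the
shape of the fiber run through all flat tori of a fixed area. These are
parametrized by the upper half plane $\HH$. The length of a given
primitive loop is a function on $\HH$ without critical points, and it
tends to zero at exactly one cusp. We close each cusp in such a way that
its own loop bounds a disk, after making the other directions long.
Every short loop in a fiber can then slide to its cusp and disappear.

Write points of $\HH$ as $\tau=x+ie^r$ and let $(u,v)$ be coordinates on
$T^2=\R^2/\Z^2$. We use metrics of the form
\begin{equation}\label{eq:metric}
  dr^2+\alpha(r)^2dx^2+\beta(r)^2dv^2+\phi(r)^2\theta^2,
  \qquad \theta:=du+x\,dv.
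\end{equation}
For $\eps>0$ the choice
\begin{equation}\label{eq:homogeneous}
  \alpha=e^{-r},\qquad \beta=\eps e^{r/2},\qquad \phi=\eps e^{-r/2}
\end{equation}
defines an $\SL(2,\Z)$-invariant metric $h_\eps$ on $\HH\times T^2$. The
quotient by the principal congruence subgroup of level three is a torus
bundle over a sphere with four cusps. Cut off each cusp at $r=R$ and
collapse the $u$-circles there. The result is a closed connected
orientable four-manifold $N$; see section~\ref{sec:manifold}.

A {\bf profile} with parameter $\eps\in(0,1/3]$ consists of a number
$R\ge3$ and smooth functions $\alpha,\beta,\phi:[0,R]\to\R$ subject to
the following conditions.
\begin{description}
\item[(P0)] The identities~(\ref{eq:homogeneous}) hold on $[0,1]$.
\item[(P1)] $1/3\le\alpha\le1$ everywhere and $\alpha=1/3$ on $[R-1,R]$.
\item[(P2)] $\beta'>0$ on $[0,R-1)$ and $\beta=1$ on $[R-1,R]$.
\item[(P3)] $\phi'<0$ everywhere and $\phi(r)=2\pi(R-r)$ near $r=R$.
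\end{description}
These conditions imply
\begin{equation}\label{eq:order}
  0\le\phi\le\eps\le\beta\le1 .
\end{equation}
The {\bf metric of the profile} is given by~(\ref{eq:metric}) on the
four cusps and by $h_\eps$ elsewhere. It is a smooth metric on $N$ by
lemma~\ref{le:smooth}.

\begin{remark}
The ingredients are classical. The metric $h_\eps$ is the homogeneous
geometry ${\rm F}^4$ of~\cite{Wa}, and the torus bundle is the open part
of an elliptic modular surface~\cite{Sh}. Collapsing along local torus
actions goes back to Cheeger and Gromov~\cite{ChGr}. Closing a cusp by
collapsing the center of a Heisenberg group is familiar from toroidal
compactifications; see~\cite{HuSc} for a Riemannian version. What we add
is that, combined as above, they leave no short closed geodesic.
\end{remark}

\subsection{Main results}\label{subsec:results}

\begin{theorem}[Shortest closed geodesic]\label{thm:length}
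The metric $g$ of any profile satisfies $\ell(N,g)=1$.
\end{theorem}

\begin{theorem}[Collapse]\label{thm:collapse}
There are a constant $C$ and a metric $G$ on $N$ such that the following
holds for every $\eps\in(0,1/3]$.
\begin{enumerate}
\item[\rm\bfseries(D)]
  There is a profile with parameter $\eps$ and $R=3$ whose metric
  $g_\eps$ satisfies $\Vol(N,g_\eps)\le C\eps$ and $g_\eps\le G$.
\item[\rm\bfseries(K)]
  There is a profile with parameter $\eps$ whose metric has volume at
  most $C\eps\log(1/\eps)$ and sectional curvature at least $-C$.
\end{enumerate}
\end{theorem}

\begin{remark}
By~(K) and rescaling, volume does not bound $\ell$ even among metrics of
sectional curvature at least $-1$. An upper curvature bound cannot be
imposed. With such a bound Klingenberg's lemma turns $\ell\ge1$ into a
lower bound for the injectivity radius, hence for the volume.
\end{remark}

\begin{theorem}[Fundamental group]\label{thm:pi1}
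Fix an integer $n\ge10$ and a finitely presented group $\Pi$. Then there
are a closed connected orientable $n$-manifold $M$ with $\pi_1(M)\cong\Pi$
and a constant $C$ such that, for every $\eps\in(0,1/3]$, some metric $g$
on $M$ satisfies
$$
  \ell(M,g)\ge1,\qquad \Vol(M,g)\le C\eps,\qquad \diam(M,g)\le C.
$$
\end{theorem}

The last result translates theorem~\ref{thm:main} into the language of
the heat flow. Its proof uses only standard arguments.

\begin{theorem}[Heat flow]\label{thm:heat}
Let $(M,g)$ be one of the manifolds of arbitrarily small volume in
theorem~\ref{thm:main}, and fix $a\in(0,1/2)$.
\begin{enumerate}
\item[\rm(i)]
  For $V=0$ every solution of~(\ref{eq:heat}) with initial action at
  most $a$ converges uniformly to a constant loop, as $s\to\infty$.
\item[\rm(ii)]
  If $V$ is sufficiently $C^1$ small and $\Ss_V$ is Morse, then $a$ is a
  regular value and $\HM^a_*(\Ll M,\Ss_V)\cong{\rm H}_*(M;\Z)$.
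\end{enumerate}
\end{theorem}

\subsection*{Outlook}

The filling radius is at most a constant times $\Vol^{1/n}$
by~\cite{Gr}. Hence theorem~\ref{thm:main} shows that the filling radius
does not bound $\ell$ either. It also shows that the loops and cycles
of~\cite{Sab,NaRo} cannot in general be improved to closed geodesics.

Three questions are not answered here. The first is~(\ref{eq:gromov}) in
dimension three. Our construction needs two dimensions for the torus and
two for its shape. The second is~(\ref{eq:gromov}) for spheres. All our
examples have Euler characteristic zero, and we do not know whether this
is necessary. The third is whether $\ell$ is bounded by a dimensional
constant times the diameter. In our examples the diameter does not tend
to zero.

\subsection{Overview}

In section~\ref{sec:manifold} we construct $N$ and its metrics. In
section~\ref{sec:geodesics} we prove theorem~\ref{thm:length}. A short
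closed geodesic would lie in the homogeneous part or in one closed cusp.
In both regions the local torus action provides two conserved momenta,
and the remaining equations have no short periodic solution.
Section~\ref{sec:collapse} proves theorem~\ref{thm:collapse}. In
section~\ref{sec:pi1} we glue two families of copies of $N$ so that each
kills the fundamental group of the other. This proves
theorem~\ref{thm:pi1} and completes the proof of theorem~\ref{thm:main}.
Section~\ref{sec:heat} returns to the heat flow.

\begin{notation}
Dots denote derivatives along a curve. Primes denote derivatives of
functions of one variable. Inequalities between metrics are inequalities
between quadratic forms.
\end{notation}

\section{The manifold}\label{sec:manifold}

\subsection{The torus bundle}

With $y=e^r$ the metric defined by~(\ref{eq:metric})
and~(\ref{eq:homogeneous}) reads
$$
  h_\eps=\frac{dx^2+dy^2}{y^2}+\eps^2\,\frac{|du+\tau\,dv|^2}{y}.
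$$
We consider it on $\HH\times\R^2$ as well as on $\HH\times T^2$. The
projection to the hyperbolic plane $\HH$ does not increase lengths, and
each torus fiber has area $\eps^2$. Let $\SL(2,\R)$ act on
$\HH\times\R^2$ by
$$
  \begin{pmatrix}k&l\\p&q\end{pmatrix}(\tau,u,v)
  =(\hat\tau,\hat u,\hat v)
  :=\Bigl(\frac{k\tau+l}{p\tau+q},\;ku-lv,\;-pu+qv\Bigr).
$$
This action is isometric, because
$$
  d\hat u+\hat\tau\,d\hat v=\frac{du+\tau\,dv}{p\tau+q},\qquad
  {\rm Im}\,\hat\tau=\frac{y}{|p\tau+q|^2}.
$$
It preserves orientation, and $\SL(2,\Z)$ acts on $\HH\times T^2$.

Let $\Gamma$ be the kernel of $\SL(2,\Z)\to\SL(2,\Z/3)$. We need the
following standard facts. The group $\Gamma$ acts freely on $\HH$. The
quotient $\Gamma\backslash\HH$ is a sphere with four cusps and has area
$4\pi$. Every element of $\Gamma$ other than the identity either has
trace of absolute value at least three, or is conjugate in $\SL(2,\Z)$
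to a translation $\tau\mapsto\tau+3j$ with $j\in\Z\setminus\{0\}$. These
translations, together with the identity, form the stabilizer of
$\infty$ in $\Gamma$. Any two images of the horoball $\{y>1\}$ under
$\SL(2,\Z)$ are equal or disjoint.

Set
$$
  E:=\Gamma\backslash(\HH\times T^2).
$$
The horoballs determine four disjoint open subsets of $E$, the
{\bf cusps}. As $\Gamma$ is normal, an element of $\SL(2,\Z)$ identifies
each cusp isometrically with the quotient of $\{r>0\}\subset\HH\times T^2$
by the group generated by
$$
  \sigma(r,x,u,v):=(r,\,x+3,\,u-3v,\,v).
$$
We fix these identifications. The forms $dr$, $dx$, $dv$, $\theta$ are
$\sigma$-invariant. Hence~(\ref{eq:metric}) is well defined on each cusp.

\subsection{Closing the cusps}

Fix a profile and consider
$$
  \tilde Z:=\R\times(\R/\Z)\times\{w\in\C:|w|<R\}
$$
with coordinates $(x,v,w)$. The substitution $w=(R-r)e^{2\pi iu}$
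identifies $\{w\ne0\}$ with $\{0<r<R\}\subset\HH\times T^2$. The map
$\sigma$ extends smoothly to $\tilde Z$ by
$$
  \sigma(x,v,w)=(x+3,\,v,\,e^{-6\pi iv}w).
$$
The quotient $Z:=\tilde Z/\langle\sigma\rangle$ is an open disk bundle
over a two-torus. We call $Z$ a {\bf closed cusp} and its zero section
$\{w=0\}=\{r=R\}$ the {\bf core}. Define $N$ by replacing each of the
four cusps of $E$ by a copy of $Z$, glued along $\{0<r<R\}$. This is a
closed connected orientable manifold. Its diffeomorphism type does not
depend on $R$.

\begin{lemma}\label{le:smooth}
The metric $g$ of a profile is a smooth Riemannian metric on $N$. Each
core is a totally geodesic flat unit square torus.
\end{lemma}

\begin{proof}
By~(P0) the two definitions of $g$ agree on $\{0<r\le1\}$. The functions
$\alpha,\beta,\phi$ are positive on $[0,R)$, so it remains to look at the
core. There we have
\begin{equation}\label{eq:polar}
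  dr^2+4\pi^2(R-r)^2\theta^2=|dw+2\pi i\,xw\,dv|^2 .
\end{equation}
Hence~(P1)--(P3) show that
$$
  g=\tfrac19dx^2+dv^2+|dw+2\pi i\,xw\,dv|^2
$$
near $w=0$. This is smooth and positive definite. The core is the fixed
point set of the isometric circle action which rotates $w$, so it is
totally geodesic. Its metric is $\frac19dx^2+dv^2$ with $x\in\R/3\Z$ and
$v\in\R/\Z$.
\end{proof}

The {\bf homogeneous part} $N_0\subset N$ is the complement of the four
compact sets $\{r\ge1\}\subset Z$. On $N_0$ the metric $g$ equals $h_\eps$.

\begin{lemma}[Short loops]\label{le:loops}
Let $\gamma$ be a loop in $(N,g)$ of length less than one. Then one of
the following holds.
\begin{enumerate}
\item[\rm(a)]
  The loop lies in $N_0$ and lifts to a loop in $\HH\times T^2$.
\item[\rm(b)]
  The loop lies in a closed cusp and lifts to a loop in $\tilde Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma$ meets $\{r\ge1\}$ in some closed cusp. The function
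$r$ is $1$-Lipschitz and $\gamma$ is closed, so $\gamma$ stays in
$\{r>1/2\}$. Since $\alpha\ge1/3$, the total variation of $x$ along
$\gamma$ is less than three. Thus the lift to $\tilde Z$ closes up, and
(b) holds.

Otherwise $\gamma$ lies in $N_0$. Lift it to a path in $\HH\times T^2$.
The endpoints project to points $\tau$ and $A\tau$ of $\HH$, where
$A\in\Gamma$, and their hyperbolic distance $d$ is less than one. We must
show that $A$ is the identity. If $|{\rm tr}\,A|\ge3$, then
$2\cosh(d/2)\ge3$, which contradicts $d<1$. If $A$ is parabolic, conjugate
in $\SL(2,\Z)$ so that $A\tau=\tau+3j$ with $j\ne0$. Because $\gamma$
lies in $N_0$, we still have ${\rm Im}\,\tau<e$. Therefore
$$
  2\sinh(d/2)=\frac{3|j|}{{\rm Im}\,\tau}>\frac3e>1.1>2\sinh(1/2),
$$
which again contradicts $d<1$. Hence (a) holds.
\end{proof}

\section{Solutions of the geodesic equation}\label{sec:geodesics}

\subsection{Conservation laws}

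Let $\gamma=(r,x,u,v)$ be a unit speed geodesic of a metric of the
form~(\ref{eq:metric}), where $x$ is a real coordinate. The vector fields
$\p_u$ and $\p_v$ are Killing fields. Hence the {\bf momenta}
\begin{equation}\label{eq:momenta}
  I:=\langle\dot\gamma,\p_u\rangle=\phi^2\,\theta(\dot\gamma),\qquad
  K:=\langle\dot\gamma,\p_v\rangle=\beta^2\dot v+xI
\end{equation}
are constant. Since $|\p_u|=\phi$, we have
\begin{equation}\label{eq:I-bound}
  |I|\le\phi
\end{equation}
along $\gamma$. The Euler--Lagrange equations for $x$ and $r$ are
\begin{align}
  \frac{d}{dt}\bigl(\alpha^2\dot x\bigr)&=I\dot v,\label{eq:x}\\
  \ddot r&=\alpha\alpha'\dot x^2+\beta\beta'\dot v^2
  +\frac{\phi'}{\phi^3}\,I^2.\label{eq:r}
\end{align}

On $\tilde Z$ the Killing fields $\p_u$ and $\p_v$ extend smoothly over
the core, where $\p_u$ vanishes. So do $x$, $v$, $\alpha$ and $\beta$.
By continuity, $I$ and $K$ are constant and the relations
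$K=\beta^2\dot v+xI$, (\ref{eq:I-bound}) and~(\ref{eq:x}) hold along all
geodesics of $\tilde Z$. We use~(\ref{eq:r}) only for geodesics which
miss the core.

\subsection{The homogeneous part}

\begin{proposition}\label{prop:homogeneous}
The manifold $(\HH\times T^2,h_\eps)$ has no closed geodesic.
\end{proposition}

\begin{proof}
Assume there is one, and lift it to a unit speed geodesic $\gamma$ of
$\HH\times\R^2$. The projection of $\gamma$ to $\HH$ is periodic. The
momenta define a linear form $\xi\mapsto\langle\dot\gamma,\xi\rangle$ on
the plane of constant vector fields spanned by $\p_u$ and $\p_v$. This
form vanishes on some line. The isometric action of $\SL(2,\R)$ is
transitive on such lines and preserves periodicity of the projection to
$\HH$. Thus we may assume that $I=0$.

By~(\ref{eq:x}) the function $\alpha^2\dot x$ is constant. As $x$ is
periodic, $\dot x$ has a zero and so vanishes identically. Now
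(\ref{eq:r}) and~(\ref{eq:homogeneous}) give
$\ddot r=\frac12\beta^2\dot v^2\ge0$. Since $r$ is periodic, it is
constant and $\dot v=0$. Finally $\theta(\dot\gamma)=0$, because $I=0$.
Hence $\dot\gamma=0$, a contradiction.
\end{proof}

\subsection{The closed cusps}

\begin{proposition}\label{prop:cusp}
For every profile, each closed geodesic of $\tilde Z$ has length at least
one.
\end{proposition}

\begin{proof}
Assume that $\gamma$ is a closed unit speed geodesic of $\tilde Z$ with
period $L<1$. The real valued functions $x$ and $r$ are $L$-periodic along
$\gamma$. Integrals are taken over one period. We reach a contradiction
in three steps.

\vspace{.1cm}\noindent
{\bf Step 1.} {\it $I=0$.}

\vspace{.1cm}\noindent
Suppose $I\ne0$. Then $\gamma$ misses the core by~(\ref{eq:I-bound}).
Consider the periodic function
$$
  \zeta:=\beta^2\dot v=K-xI.
$$
It satisfies $\dot\zeta=-I\dot x$. Hence~(\ref{eq:x}) becomes
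\begin{equation}\label{eq:sturm}
  \frac{d}{dt}\bigl(\alpha^2\dot\zeta\bigr)=-\frac{I^2}{\beta^2}\,\zeta.
\end{equation}
Integration gives $\int\zeta/\beta^2=0$, so $\zeta$ has a zero.
Wirtinger's inequality on the interval of length $L$ starting at this
zero yields $\int\zeta^2\le(L/\pi)^2\int\dot\zeta^2$. Moreover,
$|I|\le\phi\le\beta$ by~(\ref{eq:I-bound}) and~(\ref{eq:order}).
Multiply~(\ref{eq:sturm}) by $\zeta$, integrate by parts, and use~(P1) to
obtain
$$
  \frac19\int\dot\zeta^2
  \le\int\alpha^2\dot\zeta^2
  =\int\frac{I^2}{\beta^2}\,\zeta^2
  \le\int\zeta^2
  \le\frac{L^2}{\pi^2}\int\dot\zeta^2 .
$$
Since $L<1<\pi/3$, it follows that $\zeta\equiv0$. Thus $\dot v=0$ and
$\dot x=0$. Now~(\ref{eq:r}) and~(P3) give $\ddot r=\phi'I^2/\phi^3<0$
for all $t$. This is impossible for a periodic function.

\vspace{.1cm}\noindent
{\bf Step 2.} {\it $\dot x=0$ and $\dot v=0$.}

\vspace{.1cm}\noindent
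By step~1 and~(\ref{eq:x}) the function $\alpha^2\dot x$ is constant, so
$\dot x=0$ by periodicity of $x$. Furthermore $\beta^2\dot v=K$. Suppose
$K\ne0$. We claim that $r\ge R-1$ along $\gamma$. If $\gamma$ meets the
core, this follows from $L<1$. Otherwise~(\ref{eq:r}) applies and gives
$$
  \ddot r=\frac{\beta'}{\beta^3}\,K^2\ge0 .
$$
Then $r$ is constant and $\beta'(r)=0$, so the claim follows from~(P2).

By the claim $\beta=1$ along $\gamma$. Hence $\dot v=K$ with
$0<|K|\le1$. During one period $v$ changes by $KL$, and $0<|KL|<1$. This
contradicts the fact that $v\in\R/\Z$ closes up. Thus $K=0$ and
$\dot v=0$.

\vspace{.1cm}\noindent
{\bf Step 3.} {\it The velocity of $\gamma$ vanishes somewhere.}

\vspace{.1cm}\noindent
If $\gamma$ lies in the core, on which $(x,v)$ are coordinates, this is
step~2. Otherwise the minimum of $r$ along $\gamma$ is attained off the
core. At that point $\dot r=0$, while $\theta(\dot\gamma)=0$ by step~1
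and $\dot x=\dot v=0$ by step~2. This proves step~3, which contradicts
$|\dot\gamma|=1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:length}]
By lemma~\ref{le:loops} a closed geodesic of length less than one lifts
to a closed geodesic of the same length, either in $(\HH\times T^2,h_\eps)$
or in $\tilde Z$. Propositions~\ref{prop:homogeneous} and~\ref{prop:cusp}
exclude both cases. By lemma~\ref{le:smooth} the cores contain closed
geodesics of length one.
\end{proof}

\section{Volume, diameter, and curvature}\label{sec:collapse}

\begin{proof}[Proof of theorem~\ref{thm:collapse}]
Fix once and for all a smooth function $\alpha:[0,\infty)\to[1/3,1]$
which equals $e^{-r}$ on $[0,1]$ and $1/3$ on $[2,\infty)$. It exists
because $e^{-1}>1/3$, and it satisfies~(P1) for every $R\ge3$.

\vspace{.1cm}\noindent
{\bf Step 1.} {\it The metric of any profile has volume at most
$4\pi\eps^2+12\eps(R-1)$.}

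\vspace{.1cm}\noindent
The part $N_0$ fibers over a surface of area less than $4\pi$ with fibers
of area $\eps^2$. Each of the four sets $\{r\ge1\}$ has volume
$3\int_1^R\alpha\beta\phi\,dr$, and this is at most $3\eps(R-1)$ by~(P1)
and~(\ref{eq:order}).

\vspace{.1cm}\noindent
{\bf Step 2.} {\it For $R\ge3$ and $\eps\in(0,1/3]$ there is a function
$\phi$ as in~{\rm(P3)} which equals $\eps e^{-r/2}$ on $[0,R-1/2]$ and
satisfies}
$$
  -2\pi\le\phi'<0,\qquad \phi\le2\pi(R-r),\qquad \phi''\le\phi/2 .
$$

\noindent
Set $\phi_1:=\eps e^{-r/2}$, $\phi_2:=2\pi(R-r)$ and
$\delta:=\phi_1(R)/2$. Choose a smooth convex function $\psi$ with
$\psi(t)=\max\{t,0\}$ for $|t|\ge\delta$. Then $0\le\psi'\le1$. Define
$$
  \phi:=\phi_1-\psi(\phi_1-\phi_2).
$$
On $[0,R-1/2]$ we have $\phi_1-\phi_2\le1/3-\pi<-\delta$, so $\phi=\phi_1$.
Near $R$ we have $\phi_1-\phi_2>\delta$, so $\phi=\phi_2$. The derivative
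$\phi'=(1-\psi')\phi_1'+\psi'\phi_2'$ lies in $[-2\pi,0)$. Together with
$\phi(R)=0$ this gives $0\le\phi\le2\pi(R-r)$. Finally
$$
  \phi''=(1-\psi')\,\frac{\phi_1}{4}-\psi''\,(\phi_1'-\phi_2')^2
  \le(1-\psi')\,\frac{\phi_1}{4}.
$$
Where $\psi'<1$ we have $\phi_1-\phi_2<\delta$, hence
$\phi\ge\phi_1-\delta\ge\phi_1/2$. So $\phi''\le\phi/2$ everywhere.

\vspace{.1cm}\noindent
{\bf Step 3.} {\it We prove~{\rm(D)}.}

\vspace{.1cm}\noindent
Take $R=3$ and $\phi$ from step~2. Let $\beta$ be any function which
equals $\eps e^{r/2}$ on $[0,1]$ and satisfies~(P2). There is one since
$\eps e^{1/2}<1$. The volume bound is step~1. On the closure of $N_0$ we
have $g_\eps=h_\eps\le h_1$. On each set $\{r\ge1\}$ we have
$$
  g_\eps\le dx^2+dv^2+|dw+2\pi i\,xw\,dv|^2
$$
by~(\ref{eq:polar}) and step~2. The right hand sides are smooth metrics
which do not depend on $\eps$. These five compact sets cover $N$, so one
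metric $G$ dominates all $g_\eps$.

\vspace{.1cm}\noindent
{\bf Step 4.} {\it We prove~{\rm(K)}.}

\vspace{.1cm}\noindent
Fix a smooth function $\beta_0$ on $\R$ which equals $e^{t/2}$ for
$t\le-1$, has positive derivative for $t<0$, and equals one for $t\ge0$.
Set
$$
  R:=2\log(1/\eps)+1>3,\qquad \beta(r):=\beta_0(r-R+1),
$$
and take $\phi$ from step~2. This is a profile, because
$\beta=\eps e^{r/2}$ for $r\le R-2$. The volume bound is step~1.

On $N_0$ the metric is locally isometric to the homogeneous metric $h_1$,
so its curvature is bounded independently of $\eps$. On $\{0<r<R\}$ use
the orthonormal frame
$$
  \p_r,\qquad e_1=\alpha^{-1}\p_x,\qquad
  e_2=\beta^{-1}(\p_v-x\p_u),\qquad e_3=\phi^{-1}\p_u .
$$
The only nonzero bracket among the $e_i$ is $[e_1,e_2]=-\mu e_3$, where
$\mu:=\phi/(\alpha\beta)\le3$. Thus the level sets of $r$ have connection
coefficients of size $O(\mu)$ and curvature of size $O(\mu^2)$. Their
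shape operator is diagonal with entries
$$
  \lambda_1=\alpha'/\alpha,\qquad \lambda_2=\beta'/\beta,\qquad
  \lambda_3=\phi'/\phi,
$$
and these are constant on each level set. By the Gauss and Codazzi
equations, the curvature components which involve $\p_r$ at most once are
bounded by a universal constant times
\begin{equation}\label{eq:curvature}
  \mu^2+\max_{i\ne j}|\lambda_i\lambda_j|+\mu\max_i|\lambda_i| .
\end{equation}
On $[0,R-1/2]$ all $\lambda_i$ are bounded independently of $\eps$. On
$[R-1/2,R)$ we have $\lambda_1=\lambda_2=0$ and
$\mu|\lambda_3|=3|\phi'|\le6\pi$. So~(\ref{eq:curvature}) is uniformly
bounded.

The remaining block of the curvature operator, on the span of the
$\p_r\wedge e_i$, is diagonal with entries $-\alpha''/\alpha$,
$-\beta''/\beta$ and $-\phi''/\phi$. The first two are uniformly bounded.
The third is at least $-1/2$ by step~2. Hence the curvature operator has
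a uniform lower bound off the cores, and by continuity on all of $N$.
\end{proof}

\section{Prescribing the fundamental group}\label{sec:pi1}

We use two elementary facts. First, the components of a closed geodesic
in a Riemannian product are closed geodesics or constant, and they are no
longer than the geodesic itself. So a product has no closed geodesic of
length less than one if no factor has one. Second, a geodesic $(z,\eta)$
of a metric $dz^2+k_z$ satisfies
\begin{equation}\label{eq:neck}
  \ddot z=\tfrac12(\p_zk_z)(\dot\eta,\dot\eta),
\end{equation}
and if $z$ is constant, then $\eta$ is a geodesic of $k_z$. The gluing
pattern below is the one by which Cheeger and Gromov~\cite{ChGr} pass
from one collapsing circle to another, with $N$ in place of the circle.

\begin{proof}[Proof of theorem~\ref{thm:pi1}]
Set $m:=n-9\ge1$.

\vspace{.1cm}\noindent
{\bf Step 1.} (The manifold)

\vspace{.1cm}\noindent
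The manifold $N\times D^{m+1}$ is orientable of dimension $n-4\ge6$.
Surgery on finitely many circles in its interior produces a simply
connected compact manifold $B_2$ with boundary $N\times S^m$. Let $B_1$
be the interior connected sum of $B_2$ with a closed orientable
$(n-4)$-manifold whose fundamental group is $\Pi$. Then
$\pi_1(B_1)\cong\Pi$, and the inclusion of $\p B_1=N\times S^m$ is trivial
on fundamental groups. Define
$$
  M:=(N\times B_1)\;\cup\;\bigl([0,5]\times N\times N\times S^m\bigr)
  \;\cup\;(N\times B_2).
$$
Here a point $(z,p_1,p_2,q)$ of the neck is identified with
$(p_1,(p_2,q))\in N\times\p B_1$ if $z=0$, and with
$(p_2,(p_1,q))\in N\times\p B_2$ if $z=5$. The three pieces are orientable
and are glued in a row along connected hypersurfaces. So $M$ is closed,
connected and orientable.

The two end pieces have fundamental groups $\pi_1(N)\times\Pi$ and
$\pi_1(N)$. The first copy of $\pi_1(N)$ in the neck maps isomorphically
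onto $\pi_1(N)\times\{1\}$ in the first piece and trivially to the second
piece. The second copy maps trivially to the first piece and
isomorphically to the second. The group $\pi_1(S^m)$ maps trivially to
both. Van Kampen's theorem gives $\pi_1(M)\cong\Pi$.

\vspace{.1cm}\noindent
{\bf Step 2.} (The metric)

\vspace{.1cm}\noindent
Let $g_\eps$ and $G$ be as in theorem~\ref{thm:collapse}~(D), and let
$g_S$ be a round metric on $S^m$. Choose metrics $G_i$ on $B_i$ which are
of product form $dz^2+G\oplus g_S$ near the boundary. Attaching a
half-infinite cylinder to $B_i$ yields a complete manifold $\hat B_i$ of
positive injectivity radius. Multiply $G$, $g_S$, $G_1$, $G_2$ by one
large constant, and rescale the collar coordinate accordingly. We may
then assume that
$$
  g_\eps\le G/2\quad\text{for all $\eps$},
$$
and that none of $(N,G)$, $(S^m,g_S)$, $\hat B_1$, $\hat B_2$ has a closed
geodesic of length less than one. None of these choices depends on $\eps$.

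Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$,
$\chi'>0$ on $(0,1)$, and $\chi=1$ on $[1,\infty)$. Put
$$
  g^{(z)}:=g_\eps+\chi(z)\,(G-g_\eps).
$$
Define $g$ to be $g_\eps\oplus G_i$ on $N\times B_i$ and
$$
  dz^2+g^{(z-3)}\oplus g^{(2-z)}\oplus g_S
$$
on the neck. The two copies of $N$ carry the metrics $(g_\eps,G)$ for
$z\in[0,1]$, the metrics $(g_\eps,g_\eps)$ for $z\in[2,3]$, and the metrics
$(G,g_\eps)$ for $z\in[4,5]$. In particular $g$ is smooth.

The metric $g$ is dominated by a metric independent of $\eps$, so the
diameter is bounded. On each end piece and on each level of the neck one
factor $N$ carries $g_\eps$, while the other factors are dominated by
fixed metrics. Hence the volume is at most a constant times $\eps$.

\vspace{.1cm}\noindent
{\bf Step 3.} (No short closed geodesic)

\vspace{.1cm}\noindent
Assume that $\gamma$ is a closed geodesic of length less than one. Extend
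$z$ by zero to $N\times B_1$ and by five to $N\times B_2$. This function is
$1$-Lipschitz, so its oscillation along $\gamma$ is less than $1/2$. Hence
$\gamma$ lies in one of the sets
$$
  \{z<1\},\qquad\{0<z<3\},\qquad\{2<z<5\},\qquad\{z>4\}.
$$
The first and the last are open subsets of the products
$(N,g_\eps)\times\hat B_i$. They contain no such geodesic, by
theorem~\ref{thm:length} and the choices in step~2.

Suppose that $\gamma=(z,\gamma_1,\gamma_2,\gamma_3)$ lies in $\{0<z<3\}$.
Here the first copy of $N$ carries $g_\eps$, and~(\ref{eq:neck}) reads
$$
  \ddot z=-\tfrac12\,\chi'(2-z)\,(G-g_\eps)(\dot\gamma_2,\dot\gamma_2)\le0 .
$$
By periodicity $z$ is constant and the right hand side vanishes. So
$\gamma$ is a geodesic of a level set, which is a Riemannian product. The
components $\gamma_1$ and $\gamma_3$ are constant, by
theorem~\ref{thm:length} and step~2. If $1<z<2$, then $\chi'(2-z)>0$.
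Since $G-g_\eps$ is positive definite, $\gamma_2$ is constant too. For the
other values of $z$ the curve $\gamma_2$ is a geodesic of $G$ or of
$g_\eps$, and again it is constant. This is a contradiction.

The set $\{2<z<5\}$ is treated in the same way, with the two copies of $N$
exchanged and $\ddot z\ge0$. Thus $\ell(M,g)\ge1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
For $n=4$ take $M=N$ with the metrics $g_\eps$ of
theorem~\ref{thm:collapse}~(D). Then $\ell=1$ by theorem~\ref{thm:length},
the volume tends to zero with $\eps$, and the diameter is at most that of
$G$. For $n>4$ take the product with the unit sphere $S^{n-4}$. The last
assertion is theorem~\ref{thm:pi1}.
\end{proof}

\section{Heat flow homology}\label{sec:heat}

We quote two results. For $V=0$ the solution of~(\ref{eq:heat}) with
smooth initial loop exists for all $s\ge0$, and along some sequence
$s_j\to\infty$ it converges in $C^1$ to a closed geodesic or a constant
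loop~\cite{Ot}. If $\Ss_V$ is Morse and $a$ is a regular value, then
$\HM^a_*(\Ll M,\Ss_V)$ is isomorphic to the integral singular homology of
$\{\Ss_V\le a\}$~\cite{We-fol}. Sublevel sets are taken in the Hilbert
manifold of $W^{1,2}$ loops, where the Palais--Smale condition holds.

\begin{proof}[Proof of theorem~\ref{thm:heat}]
A closed geodesic of length $L$ has action $\Ss_0=L^2/2$. Since
$\ell(M,g)\ge1$, the functional $\Ss_0$ has no critical value in $(0,1/2)$.

(i) The action does not increase along the flow. Hence the limit along the
sequence $s_j$ has action less than $1/2$, so it is a constant loop $p$.
On a small ball about $p$ the squared distance to $p$ is convex. By the
maximum principle a solution which lies in such a ball at some time stays
there. As the solution enters every such ball, it converges uniformly to
$p$.

(ii) Choose $\eta>0$ such that $J:=[a-2\eta,a+2\eta]\subset(0,1/2)$. If
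$V$ is sufficiently $C^1$ small, then $\Ss_V$ has no critical value in
$J$. Otherwise there would be potentials $V^j\to0$ in $C^1$ and loops
$\gamma_j$ with $\nabla_t\dot\gamma_j=-\nabla V^j_t(\gamma_j)$ and action in
$J$. These loops are bounded in $C^2$, so a subsequence converges in $C^1$
to a closed geodesic with action in $J$, which is impossible.

Assume in addition that $|V|\le\eta$. Then
$$
  \{\Ss_V\le a-2\eta\}\subset\{\Ss_0\le a-\eta\}
  \subset\{\Ss_V\le a\}\subset\{\Ss_0\le a+\eta\}.
$$
By the deformation lemma the composition of any two consecutive inclusions
is a homotopy equivalence. Hence the middle inclusion is both surjective
and injective on homology. Finally, $\Ss_0$ has no positive critical value
up to $a-\eta$, so $\{\Ss_0\le a-\eta\}$ deformation retracts onto the
constant loops; see~\cite[ch.~1]{Kl}. Therefore
$$
  \HM^a_*(\Ll M,\Ss_V)\cong{\rm H}_*(\{\Ss_V\le a\};\Z)
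  \cong{\rm H}_*(M;\Z).\qedhere
$$
\end{proof}

\end{document}
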